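\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,hyperref,cleveref}
\usepackage{fullpage}
\usepackage{framed}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\epsilon}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Paren}[1]{\left(#1\right)}

\title{Approximating Deterministic Communication Complexity \\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the problem of approximating deterministic communication complexity: the input is an $N \times N$ Boolean matrix, and the task is to compute a cheapest protocol for it. We give a randomized algorithm that runs in time polynomial in $N$ and outputs a protocol of cost $O(D^3)$, where $D$ is the optimum. To our knowledge, the best previous polynomial-time guarantee was exponential in $D$, and a polynomial estimate of $D$ was known only under the log-rank conjecture. As a consequence, the biclique partition number and the nonnegative rank of a Boolean matrix can be approximated to within a quasi-polynomial function of the optimum. The algorithm uses a variant of Manurangsi's semi-definite relaxation for Maximum Balanced Biclique~\cite{Man26}.
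\end{abstract}

\section{Introduction}

The \emph{deterministic communication complexity} $D(M)$ of a matrix $M \in \{0,1\}^{X \times Y}$ is the number of bits that Alice, holding $x \in X$, and Bob, holding $y \in Y$, must exchange in the worst case so that both learn $M(x,y)$. In the paper that introduced this quantity, Yao~\cite{Yao79} asked how hard it is to compute from the matrix. Kushilevitz and Weinreb~\cite{KW09} proved hardness of approximation under cryptographic assumptions, and the exact problem was recently shown to be NP-hard~\cite{HIL25,GHM25}.

In this work, we ask whether $D(M)$ can at least be determined \emph{up to a polynomial}, in time polynomial in $N = \max\{|X|,|Y|\}$. Several classical parameters do determine it in this sense. One is the logarithm of the number of monochromatic rectangles needed to partition $M$~\cite{AUY83}. Another is the logarithm of the nonnegative rank~\cite{LS88}. However, these are optimization problems over rectangles or nonnegative factorizations, and no efficient algorithm is known for them either.

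The parameter that we can compute is the real rank $r$ of $M$, which satisfies $\log r \leq D(M)$~\cite{MS82}. The log-rank conjecture of Lov\'asz and Saks~\cite{LS88} asserts that $D(M) \leq (\log r)^{O(1)}$, so it predicts a positive answer to our question. The best upper bound we know of is $D(M) = O(\sqrt{r})$, due to Sudakov and Tomon~\cite{ST} following Lovett~\cite{Lov16}. The rank therefore locates $D = D(M)$ only between $D$ and $2^{O(D)}$. Together with the trivial protocol of cost $\lceil \log N \rceil + 1$, this gives an approximation ratio of $O(\log N / \log\log N)$. We are not aware of a better polynomial-time guarantee for general Boolean matrices.

\subsection{Our Contribution}

We answer the question positively, without the log-rank conjecture. Our algorithm also finds the protocol.

\begin{theorem}[Main Theorem] \label{thm:main}
There is a randomized polynomial-time algorithm that, given a Boolean matrix $M$ with at most $N$ rows and columns, outputs a correct deterministic protocol for $M$. With probability at least $1 - 1/N$, the protocol has cost $O(D(M)^3)$. In particular, deterministic communication complexity admits an $O((\log N)^{2/3})$-approximation.
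\end{theorem}

The same algorithm applies to the \emph{biclique partition number}, which is the least number of rectangles that partition the $1$-entries of $M$. For this problem, Chandran, Issac and Karrenbauer~\cite{CIK16} gave an $O(N/\log N)$-approximation. Approximation within $N^{1-\gamma}$ is hard for every constant $\gamma > 0$~\cite{CHHK14}.

\begin{corollary} \label{cor:partition}
Given a Boolean matrix of nonnegative rank $t \geq 2$, one can find in randomized polynomial time a partition of its $1$-entries into $2^{O(\log^3 t)}$ rectangles. Hence the biclique partition number and the nonnegative rank of Boolean matrices can both be approximated to within a factor of $N / 2^{\Omega((\log N)^{1/3})}$.
\end{corollary}

\paragraph{Proof Overview.}
We begin with two known reductions. Nisan and Wigderson~\cite{NW95} showed how to build a protocol for a low-rank matrix from large monochromatic rectangles in its submatrices. Gavinsky and Lovett~\cite{GL14} observed that, in a matrix of rank $r$, it suffices for these rectangles to be monochromatic up to an $O(1/r)$ fraction of their entries. Both reductions are efficient.

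The required rectangles exist: every submatrix of $M$ has a monochromatic rectangle containing a $2^{-D}$ fraction of its rows and of its columns. Finding one is a balanced biclique problem, and the second reduction allows us a few non-edges. We solve this problem as follows.

\begin{theorem}[Main SDP Rounding] \label{thm:sdp-main}
There is a randomized algorithm that takes a bipartite graph $G = (U,V,E)$ with at most $N$ vertices on each side, an integer $d \geq 1$ and $\eps \in (0,1/2]$, and runs in time $2^{O(d^2)} \poly(N, \log(1/\eps))$. It either fails or outputs $U' \subseteq U$ and $V' \subseteq V$ such that
\[
|U'||V'| \geq \eps^{200 d}\, |U||V| \qquad \text{and} \qquad |(U' \times V') \setminus E| \leq \eps\, |U'||V'|.
\]
If $G$ has a biclique with at least $2^{-d}|U|$ vertices in $U$ and $2^{-d}|V|$ vertices in $V$, then the algorithm fails with probability at most $N^{-5}$.
\end{theorem}

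With $d = D$ and $\eps = \Theta(1/r)$, the reductions give a protocol of cost $O(D \log^2 r) \leq O(D^3)$. The running time is polynomial when $D \leq \sqrt{\log N}$. For larger $D$, the trivial protocol already has cost $O(D^2)$.

\Cref{thm:sdp-main} is related to the algorithm of Manurangsi~\cite{Man26} for Maximum Balanced Biclique. He adds \emph{fractional degree constraints} to the natural semi-definite program (SDP), restricts to the heavy vertices, and shifts the vectors so that non-edges become negatively correlated. He then counts surviving edges and non-edges, rather than vertices, and extracts a biclique from the resulting dense subgraph. We use a variant of his relaxation and his restriction to heavy vertices, and we also shift the vectors.

\paragraph{Why a Feasible Solution Is Not Enough.}
In~\cite{Man26}, the dense subgraph comes from Gaussian thresholding. The negative correlation available there has order $2^{-d}$. Reaching non-edge density $\eps$ in this way keeps only an $\eps^{2^{O(d)}}$ fraction of the vertices, which again leads to protocols of exponential cost.

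Lovett~\cite{Lov26} recently avoided this exponential loss for independent sets. He uses the odd-moment positivity argument of Kelley and Meka~\cite{KM23,KLM24} to show that either the graph is sparse, or conditioning on one vertex raises many SDP marginals by a constant factor. Given an independent set of density $2^{-d}$, his algorithm finds a set of edge density $\eps$ and relative size $\eps^{O(d^2)}$ in time $N^{O(d)}$. A bipartite version of that theorem, combined with the reductions above, would give cost $O(D^4)$ in quasi-polynomial time.

The time $N^{O(d)}$ arises because each conditioning uses up one level of the Lasserre hierarchy. It is tempting to solve a basic SDP afresh after each step, but an arbitrary feasible solution need not be related to any actual biclique. For instance, $G$ may be the disjoint union of a graph containing the biclique and an integrality gap instance. If the solution is supported on the second part, then the first step discards the biclique for good.

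\paragraph{Our SDP Relaxation.}
We therefore give the relaxation an objective. Fix target sizes $a_U, a_V$ and an integer $q \geq 2$. For each side $S \in \{U,V\}$, write
\[
\rho_S = \frac{a_S}{|S|} \qquad \text{and} \qquad T_{ij} = \frac{\langle u_i, u_j \rangle}{\rho_S^2} \quad \text{for } i,j \in S.
\]
The program is shown in \Cref{fig:sdp}. Its constraints are those of~\cite{Man26}, with unequal sides allowed, and with the nonnegativity and degree constraints also imposed within each side. The objective is a convex function of the Gram matrix. A biclique with $a_U$ and $a_V$ vertices gives a feasible solution, by assigning $e$ to its vertices and $0$ to the rest.

\begin{figure}[htbp]
\begin{framed}
\begin{align}
\text{Minimize} \qquad & \Phi = \E_{i,j \in U} T_{ij}^q + \E_{i,j \in V} T_{ij}^q \nonumber \\
\text{Subject to} \qquad & \|e\|^2 = 1 \nonumber \\
& \|u_i\|^2 = \langle u_i, e \rangle &&\forall i \in U \cup V \nonumber \\
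& \sum_{i \in S} \langle u_i, e \rangle = a_S &&\forall S \in \{U,V\} \label{eq:size} \\
& \langle u_i, u_j \rangle = 0 &&\forall (i,j) \in (U \times V) \setminus E \label{eq:nonedge} \\
& \langle u_i, u_j \rangle \geq 0 &&\forall i,j \in U \cup V \label{eq:nonneg} \\
& \sum_{j \in S} \langle u_i, u_j \rangle = a_S \langle u_i, e \rangle &&\forall i \in U \cup V,\ S \in \{U,V\} \label{eq:degree}
\end{align}
\end{framed}
\caption{SDP Relaxation with a Moment Objective} \label{fig:sdp}
\end{figure}

The optimum is useful whatever its value. If it is small, the degree constraints show that many vertices are heavy, and the positivity argument shows that there are few non-edges among them. If it is large, we use the fact that moving toward an actual biclique cannot decrease $\Phi$. This forces \emph{every} actual biclique to be correlated with the large entries of $T$. Thresholding a random row of $T$ then has a fair chance of producing a smaller graph in which the biclique is denser, and we can solve the SDP again there.

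We also let the size of this smaller graph depend on the gain in density. We take this trade-off from the sifting argument of Kelley and Lyu~\cite{KL25}. It is what gives $\eps^{O(d)}$ in place of $\eps^{O(d^2)}$. The details are in \Cref{sec:rounding}.

\section{Preliminaries}

All logarithms are to base $2$, and ranks are over the reals. Averages over a finite set are uniform, and $\|w\|_p = (\E_i |w_i|^p)^{1/p}$. We write $q' = q/(q-1)$ for the conjugate exponent of $q$. A protocol is a binary tree whose leaves are labeled with outputs, and its cost is its depth.

\subsection{Moment and Threshold Bounds}

The first lemma is a form of the positivity argument in~\cite{KM23,KLM24,Lov26}.

\begin{lemma} \label{lem:moment}
Let $P, Q$ be finite nonempty sets, let $z_i$ be a vector for each $i \in P \cup Q$, and let $\ell \geq 1$ be odd. Suppose that $x_{ij} := 1 + \langle z_i, z_j \rangle \geq 0$ for all $i,j$. Then
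\[
\Pr_{i \in P,\, j \in Q}[x_{ij} = 0] \;\leq\; 4^{-\ell} \max_{R \in \{P,Q\}} \E_{i,j \in R} x_{ij}^{2\ell+1}.
\]
\end{lemma}

\begin{proof}
For $R \in \{P,Q\}$ and $m \geq 1$, let $Z_R^m = \E_{i \in R} z_i^{\otimes m}$. Then $\E_{i,j \in R} (x_{ij}-1)^m = \|Z_R^m\|^2 \geq 0$. Since $x - 1 \leq x^2/4$ for all real $x$ and $\ell$ is odd, we get
\[
\|Z_R^{\ell+1}\|^2 \leq \|Z_R^{\ell+1}\|^2 + \|Z_R^{\ell}\|^2 = \E_{i,j \in R} x_{ij}(x_{ij}-1)^{\ell} \leq 4^{-\ell} \E_{i,j \in R} x_{ij}^{2\ell+1}.
\]
As $\ell + 1$ is even, the probability in the statement is at most
\[
\E_{i \in P,\, j \in Q} (x_{ij}-1)^{\ell+1} = \langle Z_P^{\ell+1}, Z_Q^{\ell+1} \rangle \leq \|Z_P^{\ell+1}\| \, \|Z_Q^{\ell+1}\|. \qedhere
\]
\end{proof}

The second lemma turns a weight vector into a set. The sampling procedure does not depend on $f$, which will be the unknown biclique.

\begin{lemma} \label{lem:threshold}
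Let $q \geq 39$ and $\theta = 1/(2q)$. Given a nonzero $w \in \mathbb{R}_{\geq 0}^S$, one can efficiently sample a nonempty set $W \subseteq S$ with the following property. For every $f \in [0,K]^S$ with $\E_i w_i f_i \geq 1.04 \|w\|_{q'}$,
\[
\Pr\left[ \E_{i \in W} f_i \geq 1.01 \Paren{\frac{|W|}{|S|}}^{-\theta} \right] \geq \frac{1}{100 K}.
\]
\end{lemma}

\begin{proof}
Identify $S$ with $\{1,\dots,n\}$ so that $w_1 \geq \dots \geq w_n$, and put $w_{n+1} = 0$ and $\mu_s = s/n$. We output $W = \{1,\dots,s\}$ with probability proportional to $p_s = (w_s - w_{s+1}) \mu_s^{1-\theta}$.

Let $h_s = \mu_s^{\theta} \cdot \frac{1}{s}\sum_{i \leq s} f_i \in [0,K]$. Summation by parts gives $\sum_s p_s h_s = \E_i w_i f_i$. Next, let $\bar w(y) = w_s$ for $y \in (\mu_{s-1}, \mu_s]$. Summation by parts and H\"older's inequality give
\[
\sum_s p_s = \int_0^1 \bar w(y) (1-\theta) y^{-\theta} \, dy \leq \|w\|_{q'} \Paren{\int_0^1 y^{-1/2} \, dy}^{1/q} = 2^{1/q} \|w\|_{q'}.
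\]
The mean of $h_s$ is therefore at least $1.04 \cdot 2^{-1/q} \geq 1.02$. Since $h_s \leq K$, we have $h_s \geq 1.01$ with probability at least $0.01/K$.
\end{proof}

\subsection{Rectangle Extraction Lemma}

The extraction step in~\cite{Man26} chooses a few rows and deletes their non-neighbors. In a low-rank matrix, choosing a basis takes care of all the other rows as well. This observation is due to Gavinsky and Lovett, and we include its short proof.

\begin{lemma}[\cite{GL14}] \label{lem:extraction}
Let $P$ be a Boolean matrix of rank at most $r$, and let $\beta \in \{0,1\}$. If at most a $\frac{1}{4(r+1)}$ fraction of the entries of $P$ differ from $\beta$, then one can find in polynomial time an all-$\beta$ rectangle with at least half of the rows and half of the columns.
\end{lemma}

\begin{proof}
Subtract $\beta$ from every entry to obtain a matrix $P'$ of rank at most $r+1$. Let $A$ be the set of rows of $P'$ in which at most a $\frac{1}{2(r+1)}$ fraction of the entries are nonzero. By Markov's inequality, $A$ contains at least half of the rows. Choose at most $r+1$ rows of $A$ that span all rows of $A$, and let $B$ be the set of columns on which the chosen rows all vanish. Then $B$ contains at least half of the columns, and $P'$ vanishes on $A \times B$.
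\end{proof}

\section{The Rounding Algorithm and Proof of \Cref{thm:sdp-main}}
\label{sec:rounding}

\Cref{fig:rounding} describes one run of the algorithm. We analyze it assuming exact arithmetic, and discuss precision at the end of the section.

\begin{figure}[htbp]
\begin{framed}
Let $\ell$ be the least odd integer with $\ell \geq 19 + \log(1/\eps)$. Let $q = 2\ell+1$ and $\theta = 1/(2q)$. Start with $a_S = \lceil 2^{-d} |S| \rceil$ for $S \in \{U,V\}$.
\begin{enumerate}
\item \textbf{SDP:} Solve the program in \Cref{fig:sdp} for the current $U, V, a_U, a_V$. Abort if it is infeasible.
\item \textbf{Heavy Sets:} If $\Phi \leq 2 \cdot 1.1^q$, output $S' = \{ i \in S \mid \langle u_i, e \rangle \geq 0.9 \rho_S \}$ for $S \in \{U,V\}$, and stop.
\item \textbf{Weights:} Otherwise, pick $S \in \{U,V\}$ uniformly at random. Define vectors $w^i$ (for $i \in S$) and $w^*$, all indexed by $S$, by
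\[
w^i_j = T_{ij}^{q-1} \qquad \text{and} \qquad w^*_i = \|w^i\|_{q'}.
\]
With probability $1/2$, let $w = w^*$. Otherwise, sample $i$ with probability proportional to $w^*_i$ and let $w = w^i$.
\item \textbf{Thresholding:} Sample $W \subseteq S$ from $w$ using \Cref{lem:threshold}, and let $\mu = |W|/|S|$. Replace $a_S$ by $\lceil 1.01 \rho_S \mu^{-\theta} |W| \rceil$ and $S$ by $W$. Abort if the new target exceeds $|W|$. Otherwise, return to Step 1.
\end{enumerate}
\end{framed}
\caption{SDP Rounding Algorithm} \label{fig:rounding}
\end{figure}

\begin{proof}[Proof of \Cref{thm:sdp-main}]
Let $U_0, V_0$ denote the initial sides. Each completed execution of Step 4 multiplies $\rho_S$ by at least $1.01 \mu^{-\theta}$. Hence $2^{-d} \leq \rho_U, \rho_V \leq 1$ throughout the run. Since $1.01^{140} > 4$, Step 4 is completed at most $140d$ times. Moreover, the product of all the factors $\mu^{-\theta}$ is at most $4^d$, so the current sides always satisfy
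\begin{equation} \label{eq:current-size}
|U||V| \geq 4^{-d/\theta} |U_0||V_0| = 2^{-4qd} |U_0||V_0|.
\end{equation}

For a feasible solution and $i \in S$, let $c_i = \langle u_i, e \rangle$ and $y_i = c_i/\rho_S$. The size and degree constraints say that
\begin{equation} \label{eq:regular}
\E_{i \in S} y_i \overset{\eqref{eq:size}}{=} 1 \qquad \text{and} \qquad \E_{j \in S} T_{ij} \overset{\eqref{eq:degree}}{=} y_i.
\end{equation}
In particular, $T$ is nonzero on each side, so Step 3 is well defined. We first show that any output has the two required properties.

\begin{itemize}
\item \textbf{Lower Bounding the Size:} When Step 2 produces an output, each side satisfies $\E_{i,j \in S} T_{ij}^q \leq 2 \cdot 1.1^q$. By \eqref{eq:regular} and Jensen's inequality, $\|y\|_2 \leq \|y\|_q \leq 2^{1/q} \cdot 1.1 \leq 2$ on each side. By Cauchy--Schwarz,
\[
1 = \E_{i \in S} y_i \leq 0.9 + 2\sqrt{|S'|/|S|},
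\]
so $|S'| \geq |S|/400$. We have $q \leq 43 + 2\log(1/\eps) \leq 45 \log(1/\eps)$ and $400^2 \leq 2^{18}$. Therefore \eqref{eq:current-size} gives
\[
|U'||V'| \geq 2^{-18-4qd} |U_0||V_0| \geq \eps^{200d} |U_0||V_0|.
\]

\item \textbf{Upper Bounding the Non-Edges:} Shift the heavy vectors by setting $z_i = u_i/c_i - e$ for $i \in U' \cup V'$. Then
\[
x_{ij} := 1 + \langle z_i, z_j \rangle = \frac{\langle u_i, u_j \rangle}{c_i c_j}.
\]
This is nonnegative by \eqref{eq:nonneg}, and it is zero on non-edges by \eqref{eq:nonedge}. For $i,j$ on the same side, $x_{ij} = T_{ij}/(y_i y_j) \leq T_{ij}/0.81$. As $1.1/0.81 < \sqrt{2}$, each side satisfies
\[
4^{-\ell} \E_{i,j \in S'} x_{ij}^q \leq 4^{-\ell} \cdot 400^2 \cdot 2 \cdot 2^{\ell + 1/2} \leq 2^{19-\ell} \leq \eps.
\]
By \Cref{lem:moment}, at most an $\eps$ fraction of the pairs in $U' \times V'$ are non-edges.
\end{itemize}

It remains to bound the probability of reaching an output. Call the current state \emph{live} if there is a biclique with $a_U$ vertices in $U$ and $a_V$ vertices in $V$. Under the hypothesis of the theorem, the initial state is live. The SDP is feasible in every live state. We claim that if the state is live and $\Phi > 2 \cdot 1.1^q$, then the next state is live with probability at least $2^{-15-3d}$.

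Fix such a biclique. For $i \in S$, let $f_i = 1/\rho_S$ if $i$ is in the biclique and $f_i = 0$ otherwise, so that $0 \leq f_i \leq 2^d$. The corresponding feasible solution has $f_i f_j$ in place of $T_{ij}$. The feasible Gram matrices form a convex set and $T$ is optimal, so the derivative of $\Phi$ in the direction of this solution is nonnegative. That is,
\begin{equation} \label{eq:first-order}
\sum_{S \in \{U,V\}} \E_{i,j \in S} T_{ij}^{q-1} f_i f_j \;\geq\; \Phi.
\end{equation}
Let $\Lambda_S = (\E_{i,j \in S} T_{ij}^q)^{1/q}$. H\"older's inequality and $\Phi > 2 \cdot 1.1^q$ give
\[
\Lambda_U^{q-1} + \Lambda_V^{q-1} \leq 2^{1/q} \Phi^{1-1/q} < \Phi/1.1.
\]
Comparing with \eqref{eq:first-order}, some side $S$ satisfies
\begin{equation} \label{eq:good-side}
\E_{i,j \in S} T_{ij}^{q-1} f_i f_j \geq 1.1 \Lambda_S^{q-1}.
\end{equation}
Step 3 picks this side with probability $1/2$. Suppose that it does.

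For a nonzero $w \in \mathbb{R}_{\geq 0}^S$, let $g(w) = \E_i w_i f_i / \|w\|_{q'}$, and put $g(0) = 0$. Note that $g(w) \leq 2^d$. Call $w$ \emph{good} if $g(w) \geq 1.04$. Since $\|w^*\|_{q'} = \Lambda_S^{q-1}$, inequality \eqref{eq:good-side} can be rewritten as
\begin{equation} \label{eq:rows}
\E_{i \in S} f_i \, w^*_i \, g(w^i) \geq 1.1 \|w^*\|_{q'}.
\end{equation}
If $w^*$ is good, then Step 3 chooses a good vector with probability at least $1/2$. Suppose instead that $w^*$ is not good. The indices $i$ for which $w^i$ is not good then contribute at most
\[
1.04 \E_{i \in S} f_i w^*_i \leq 1.04^2 \|w^*\|_{q'}
\]
to the left side of \eqref{eq:rows}. The remaining indices contribute at least $0.018 \|w^*\|_{q'} \geq 0.018 \E_i w^*_i$. Since $f_i \, g(w^i) \leq 4^d$, an index sampled in proportion to $w^*$ has $w^i$ good with probability at least $0.018 \cdot 4^{-d}$. In both cases, Step 3 chooses a good vector with probability at least $0.009 \cdot 4^{-d}$.

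Given a good vector, \Cref{lem:threshold} shows that $\E_{i \in W} f_i \geq 1.01 \mu^{-\theta}$ with probability at least $0.01 \cdot 2^{-d}$. In that event, $W$ contains at least $1.01 \rho_S \mu^{-\theta} |W|$ vertices of the biclique, so the next state is live. The overall probability is at least $\frac{1}{2} \cdot 0.009 \cdot 0.01 \cdot 8^{-d} \geq 2^{-15-3d}$, which proves the claim.

A run whose states are all live never aborts, and it completes Step 4 at most $140d$ times. So a run produces an output with probability at least $2^{-140d(15+3d)}$. Repeating it $2^{O(d^2)} \log N$ times reduces the failure probability to $N^{-5}$.
\end{proof}

\paragraph{Precision.}
To implement Step 1, allow an additive error $\eta$ in each equality constraint. If the exact program is feasible, then the relaxed feasible region is bounded and contains a ball of radius $\eta/\poly(N)$. (Add a small multiple of the identity plus the all-ones matrix to an exact Gram matrix.) The ellipsoid method~\cite{GLS88} then finds an $\eta$-optimal point of this region in time $\poly(N, q, \log(1/\eta))$.

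Every biclique of the target size remains feasible, and the second derivative of $\Phi$ along any segment of the region is at most $N^{O(q)}$. So \eqref{eq:first-order} holds up to an error $\sqrt{\eta}\, N^{O(q)}$. The other identities hold up to $\eta N^{O(q)}$. The numerical constants above leave room for such errors, so $\eta = N^{-Cq}$ suffices for a large constant $C$. The same accuracy suffices for the sampling probabilities. Finally, the two properties of an output can be checked directly in $G$.

\section{Putting Things Together: Proof of \Cref{thm:main}}

We prove a slightly more general statement. Let $\kappa(M)$ be the least integer $d \geq 1$ such that every nonempty submatrix of $M$ has a monochromatic rectangle containing at least a $2^{-d}$ fraction of its rows and a $2^{-d}$ fraction of its columns. The protocol below is that of Nisan and Wigderson~\cite{NW95}, with the rectangles supplied by \Cref{thm:sdp-main}.

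\begin{theorem} \label{thm:general}
There is a randomized polynomial-time algorithm that, given a Boolean matrix $M$ of rank $r \geq 1$, outputs a correct protocol for $M$ of cost at most $\lceil \log N \rceil + 1$. With probability at least $1 - 1/N$, its cost is $O(\kappa^2 + \kappa \log^2(2r))$, where $\kappa = \kappa(M)$.
\end{theorem}

\begin{proof}
Delete repeated rows and columns. This does not increase $\kappa$, and a protocol for the smaller matrix is also a protocol for $M$. A row of a rank-$r$ matrix is determined by its entries in $r$ basis columns, and likewise for columns. So at most $2^r$ rows and $2^r$ columns remain. We keep $N$ at its original value.

Fix an integer $d \geq 1$, and let $\eps = \frac{1}{4(r+1)}$ and $\delta = \eps^{200d}/4$. We describe a recursive construction that is allowed to fail. Suppose that the players know that their input lies in a submatrix $P$ of rank $r'$. If $r' \leq 1$, then the $1$-entries of $P$ form a rectangle, and two more bits suffice. Otherwise, let $X'$ and $Y'$ be the rows and columns of $P$, and repeat the following step until one of them is empty.
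\begin{enumerate}
\item \textbf{Finding a Rectangle:} For each $\beta \in \{0,1\}$, apply \Cref{thm:sdp-main} to the graph of $\beta$-entries in $X' \times Y'$. If both calls fail, the construction fails. Otherwise, \Cref{lem:extraction} gives a monochromatic rectangle $A \times B$ with $|A||B| \geq \delta |X'||Y'|$.

\item \textbf{Removing a Piece:} The Frobenius rank inequality gives
\[
\rank M[A,Y'] + \rank M[X',B] \leq \rank M[X',Y'] + \rank M[A,B] \leq r' + 1.
\]
So $A \times Y'$ or $X' \times B$ has rank at most $\lceil r'/2 \rceil$. Call it the \emph{piece} of this step. Remove $A$ from $X'$ in the first case, or $B$ from $Y'$ in the second.
\end{enumerate}
Each step multiplies $|X'||Y'|$ by at most $1 - \delta$. Initially $|X'||Y'| \leq 4^r$, so the number of steps is $m \leq 1 + 2r/\delta$. The pieces partition $P$.

Alice now announces the step at which her row is removed, or that it is never removed. Bob does the same for his column. At least one of them names a step, and the input lies in the piece of the earliest step named. This takes $2\lceil \log(m+1) \rceil = O(d \log(2r))$ bits, after which the players recurse on that piece. The rank is at most $1$ after $\lceil \log r \rceil$ levels of recursion. Hence, whenever the construction does not fail, it gives a correct protocol of cost $O(d \log^2(2r))$.

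The pieces at each level are disjoint and nonempty, so the construction makes at most $2N^2 \lceil \log N \rceil$ calls to \Cref{thm:sdp-main}. It therefore takes time $2^{O(d^2)} \poly(N)$. If $d \geq \kappa$, then in every step one of the two calls satisfies the hypothesis of \Cref{thm:sdp-main}. By a union bound, the construction then fails with probability at most $1/N$.

We run the construction for every positive integer $d \leq \sqrt{\log N}$, which takes polynomial time in total. We output the cheapest of the resulting protocols and the trivial one. Its tree has $O(N)$ nodes, so it can be written out explicitly. If $\kappa \leq \sqrt{\log N}$, then the run with $d = \kappa$ gives cost $O(\kappa \log^2(2r))$ with probability at least $1 - 1/N$. Otherwise, the trivial protocol has cost $\lceil \log N \rceil + 1 \leq \kappa^2 + 2$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:main}]
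Constant matrices need no communication, so assume that $D = D(M) \geq 1$. An optimal protocol partitions every submatrix into at most $2^D$ monochromatic rectangles. The largest of them covers at least a $2^{-D}$ fraction of the entries, and hence at least that fraction of the rows and of the columns. Thus $\kappa \leq D$. The same partition shows that $r \leq 2^D$. By \Cref{thm:general}, the cost is $O(D^3)$ with probability at least $1 - 1/N$. The approximation ratio is $O(\min\{D^2, (\log N)/D\}) \leq O((\log N)^{2/3})$.
\end{proof}

\begin{proof}[Proof of \Cref{cor:partition}]
We have $r \leq t$. The supports of the $t$ terms in a nonnegative factorization are all-$1$ rectangles that cover the $1$-entries of $M$. Consider any submatrix. If at most a $\frac{1}{4(r+1)}$ fraction of its entries are $1$, then \Cref{lem:extraction} gives an all-$0$ rectangle with half of its rows and columns. Otherwise, one of the $t$ rectangles covers at least a $\frac{1}{4(r+1)t}$ fraction of its entries. Hence $\kappa = O(\log t)$, and \Cref{thm:general} gives a protocol of cost $O(\log^3 t)$. The leaves labeled $1$ form the required partition.

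For the approximation ratio, we output this partition or the partition by rows, whichever is smaller. Any such partition is also a nonnegative factorization, and both optima are at least $t$. For a sufficiently small constant $c > 0$, if $\log t \leq c (\log N)^{1/3}$, then the output has at most $\sqrt{N}$ parts. Otherwise, the ratio is at most $N/t \leq N/2^{c(\log N)^{1/3}}$.
\end{proof}

\section{Conclusion and Open Questions}

We have shown that deterministic communication complexity can be approximated up to a polynomial in randomized polynomial time. The algorithm finds nearly monochromatic rectangles with an SDP for balanced bicliques, and then uses low rank to turn them into a protocol. It gives no new bound on $D(M)$ in terms of the rank alone.

The most direct question is whether the exponent $3$ can be lowered. An analysis in terms of $\max\{\kappa, \log r\}$ cannot go below $2$. Indeed, G\"o\"os, Pitassi and Watson~\cite{GPW18} constructed matrices with biclique partition number $t$ and communication complexity $\tilde{\Omega}(\log^2 t)$. It would also be interesting to derandomize the algorithm.

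Another question is whether \emph{randomized} communication complexity can be approximated up to a polynomial. Our approach does not seem to apply. A matrix with a cheap randomized protocol may have full rank, and its hard input distributions need not be product distributions.

\end{document}
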